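# Non-uniqueness of Lions' weak solutions to the two-dimensional Navier–Stokes equations with density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** P.-L. Lions constructed global finite-energy weak solutions of the incompressible Navier–Stokes equations with density-dependent viscosity, and asked whether they are unique in two dimensions. We show that they are not. For three immiscible fluids with large viscosity ratios, and with no external force, we construct two different solutions with the same initial data. The density is bounded above and below, and the initial velocity is arbitrarily small in $W^{1,p}$ for some $p>2$. On an initial time interval both velocities are continuous and satisfy the energy equality. The mechanism is a cascade of buckling instabilities from small to large scales in a laminate of infinite rank.

## 1. Introduction

On $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ consider
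$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\operatorname{div}(2\mu(\rho)Du)+\nabla\Pi=0,\qquad \operatorname{div}u=0. \tag{1.1}
$$
Here $Du$ is the symmetric gradient and $\mu$ is continuous and positive. A *Lions weak solution* is a distributional solution of the Cauchy problem with $\rho\in L^\infty\cap C_tL^1$, $\sqrt\rho\,u\in L^\infty_tL^2$, $u\in L^2_{t,\rm loc}H^1$, and
$$
\tfrac12\int\rho|u|^2(t)+\int_0^t\!\!\int2\mu(\rho)|Du|^2\le\tfrac12\int\rho_0|u_0|^2 . \tag{1.2}
$$
Lions [17, Theorem 2.1] proved that such solutions exist globally. He left their uniqueness open, even in two dimensions [17, pp. 31–32].

### Previous results

For **constant viscosity**, uniqueness with merely bounded density was proved for sufficiently regular velocities by Danchin and Mucha [7] and by Paicu, Zhang and Zhang [21]. For densities bounded away from zero, uniqueness in the full energy class was proved by Hao, Shao, Wei and Zhang [12] in the plane and by Wang [23] in bounded domains.

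For **variable viscosity**, Desjardins [8] obtained additional regularity when $\mu(\rho_0)$ is close to a constant. Peng and Wang [22] recently extended this result, and they record uniqueness as open. The known uniqueness theorems need some regularity of the viscosity: critical Besov or multiplier regularity (Huang, Paicu and Zhang [14]), higher regularity (Abidi and Zhang [1]), or striated or patch structure [10, 16, 20]. The extension of [7] to variable viscosity is singled out in [14] as "a very challenging problem".

**Non-uniqueness** in the energy class has been obtained for the three-dimensional homogeneous equations, with a force [2] and without one [13]. For the three-dimensional inhomogeneous equations, Li [15] obtained non-uniqueness with densities in $L^p$, $p$ near $1$, and no energy inequality. None of these results concerns the two-dimensional energy class.

### The result

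**Theorem.** *There is an absolute constant $K$ with the following property. Let $\rho_1,\rho_2,\rho_3>0$ be densities whose viscosities $\mu_i=\mu(\rho_i)$ satisfy $\mu_2\ge K\mu_1$ and $\mu_3\ge K\mu_2$. Then there is $p>2$ such that, for every $\varepsilon>0$, there exist*

- *a measurable $\rho_0:\mathbb T^2\to\{\rho_1,\rho_2,\rho_3\}$, equal to $\rho_2$ outside a disc of radius $\varepsilon$,*
- *a divergence-free $u_0$ with $\|u_0\|_{W^{1,p}}\le\varepsilon$,*
- *a time $T>0$ and two global Lions weak solutions $(\rho^\pm,u^\pm)$ of (1.1) with data $(\rho_0,u_0)$,*

*with the following properties.*

1. *On $[0,T]$, the velocities $u^\pm$ are continuous and $\rho^\pm$ are transported by area-preserving homeomorphisms.*
2. *Both solutions satisfy (1.2) with equality for every $t\in[0,T]$.*
3. *For every $t>0$, $u^+\not\equiv u^-$ on $[0,t]\times\mathbb T^2$.*

Thus uniqueness fails for every continuous law with $\sup\mu>K^2\inf\mu$ on $(0,\infty)$. This includes every non-constant power law, and in particular constant kinematic viscosity, $\mu=\nu\rho$. The proof uses a large viscosity contrast and a rough density. It does not decide uniqueness for small contrast, or regularity for smooth data.

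### The idea

A finely layered viscous material that is compressed along its layers is unstable to kinking. This is Biot's internal buckling [4]. A uniform material can nevertheless remain straight.

Inside such a material we place tiny copies of itself, arranged so that they are compressed much faster. If the copies stay straight, so does the material. If more copies buckle in some bands than in others, the imbalance makes the material buckle. With infinitely many generations, both alternatives are consistent, so one microstructure has two different effective stress–strain laws. Section 3 constructs these two laws by a fixed point argument for ordinary differential equations.

Section 4 shows that one generation of effective material can be replaced by actual thin layers, with uniform control of the velocity gradient and no loss of existence time. Section 5 repeats this infinitely often, using the same layers for both laws.

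We borrow the lamination formula from Backus [3], the idea of laminates of infinite rank with growing gradients from Faraco [9], and the use of tangential regularity from [5, 16, 20]. The Lagrangian formulation follows [6]. The picture of a difference that arrives from infinitely small scales in finite time goes back to Lorenz [18].

## 2. Laws with memory and their laminates

### 2.1. States and laws

Fix a small $\delta>0$ and identify $\mathbb R^2$ with $\mathbb C$. The *state* $\omega=(z,e)$ of a matrix $F$ with $\det F>0$ is defined by
$$
\frac{F\mathbf e_2}{F\mathbf e_1}=\delta z+iy,\qquad y=\exp(2\delta^2e).
$$
So $F$ is a positive multiple of $R\begin{pmatrix}1&\delta z\\0&y\end{pmatrix}$ with $R$ a rotation. The coordinate $e$ measures compression along $\mathbf e_1$, and $z$ measures shear. Let $B$ be a variation of $F$, and let $E$ be the trace-free symmetric part of $R^TBF^{-1}R$. Then
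$$
\Theta_F(B):=\big(dz(B)/y,\ de(B)\big)=\big(2E_{12}/\delta,\ E_{22}/\delta^2\big). \tag{2.1}
$$

A *history* is a Lipschitz curve of states starting at $0$, taken up to monotone reparametrization. For $0<\eta\le1$ put
$$
d_\eta(\omega,\tilde\omega)=\inf\,\sup_t\big(|e-\tilde e|+\eta^{-1/2}|z-\tilde z|\big),
$$
where the infimum is over parametrizations on a common interval. The *cone* $\mathcal K(\vartheta,\ell)$ is the compact set of histories with $|\dot z|\le\vartheta\dot e$ and $e\le\ell$. A $C^1$ curve lies *strictly* in the cone if both inequalities are strict at all times.

A *law* is a Lipschitz map $G$ from a set of histories to positive definite symmetric $2\times2$ matrices, with entries $G_{zz},G_{ze},G_{ee}$. Along a motion $F(t)$ with $F(0)=\mathrm{Id}$, we evaluate $G$ on the history up to time $t$. The Piola stress is then
$$
S=\mathbb A\dot F-q\operatorname{cof}F,\qquad \mathbb AB:B'=G\,\Theta_F(B)\cdot\Theta_F(B'), \tag{2.2}
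$$
where $q$ is the pressure. By (2.1), a Newtonian fluid of viscosity $\mu$ has the constant law $\operatorname{diag}(\delta^2\mu,4\delta^4\mu)$.

A law on a cone has *speed at most $C$* if $|\frac d{dt}G|\le C\dot e$ along every history. Its *trace* is the function $g(e)$ obtained by evaluating $G_{ee}$ on the segment from $0$ to $(0,e)$.

### 2.2. Lamination

Let $\tau$ be a unit vector and $\mathbf n=\tau^\perp$. For $\det F=1$ write
$$
Y=F\tau,\qquad \beta=|Y|^2,\qquad F\mathbf n=\xi Y+Y^\perp/\beta . \tag{2.3}
$$
Then $(\xi,\beta)$ are coordinates on the plane of states. We regard $G$ as a quadratic form in $(dz/y,de)$ and write it as
$$
m\,(d\xi+k\,d\beta)^2+l\,d\beta^2 .
$$

Let $(G_P)$ be a family of laws and $\nu$ a probability measure on its index set. Given a history $\omega=(\xi,\beta)$, define the *sub-histories* $\omega_P=(\xi_P,\beta)$, all starting at the zero state, by
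$$
\dot\xi_P=\frac\sigma{m_P}-k_P\dot\beta,\qquad \sigma=m(\dot\xi+k\dot\beta),\qquad \Big(\frac1m,k,l\Big)=\int\Big(\frac1{m_P},k_P,l_P\Big)d\nu . \tag{2.4}
$$
Here $m_P,k_P,l_P$ are computed from $G_P$ along $\omega_P$. Sub-histories are defined for all $P$, including those outside the support of $\nu$.

The triple $(m,k,l)$ defines a law $G$, the *laminate in direction $\tau$*. It describes layers parallel to $\tau$ that share the stretch $\beta$ and the shear traction $\sigma$. From (2.4),
$$
\int\xi_P\,d\nu=\xi,\qquad \int G_P(\dot\omega_P,\dot\omega_P)\,d\nu=G(\dot\omega,\dot\omega). \tag{2.5}
$$
The velocities $\dot\xi_P$ minimize the second integral subject to having mean $\dot\xi$. A laminate of identical laws is that same law.

We use the following elementary stability estimate.

**(E)** Let $x_P=\int_0^tf_P\cdot d\chi$ and $\tilde x_P=\int_0^t\tilde f_P\cdot d\tilde\chi$. Suppose that the length of $\chi$, and the supremum and total variation of each $\tilde f_P$, are at most $B$. Suppose also that
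$$
|\chi-\tilde\chi|\le\Delta,\qquad |f_P-\tilde f_P|(t)\le B\Big(\Delta+\sup_{P',\,s\le t}|x_{P'}-\tilde x_{P'}|(s)\Big).
$$
Then $|x_P-\tilde x_P|\le C(B)\Delta$.

To prove this, write the difference as $\int(f_P-\tilde f_P)\cdot d\chi+\int\tilde f_P\cdot d(\chi-\tilde\chi)$, integrate the second term by parts, and apply Gronwall's lemma.

### 2.3. Three directions

Fix $\bar z>0$ and put $Z=z+\bar z$. We use the directions
$$
\tau_{\rm I}=\mathbf e_1,\qquad \tau_{\rm II}\parallel(1,1),\qquad\tau_{\rm III}\parallel(\delta\bar z,1).
$$
Since $\xi=\operatorname{Re}(F\mathbf n/F\tau)$, their coordinates are
$$
\begin{aligned}
&\text{I:}&&\xi=\delta z,&&\beta=1/y,\\
&\text{II:}&&\xi=\frac{\delta^2z^2+y^2-1}{(1+\delta z)^2+y^2},&&\beta=\frac{(1+\delta z)^2+y^2}{2y},\\
&\text{III:}&&\xi=\delta\bar z-\frac{(1+\delta^2\bar z^2)\,\delta Z}{y^2+\delta^2Z^2},\quad&&\beta=\frac{y+\delta^2Z^2/y}{1+\delta^2\bar z^2}.
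\end{aligned}
$$

Lamination is unchanged by coordinate changes $(\xi,\beta)\mapsto(c\xi+f_1(\beta),f_2(\beta))$. We therefore use the following coordinates instead:

- in case I, $(z,e)$;
- in case II, $(\xi/(2\delta^2)-\hat\beta^2/4,\ \hat\beta)$, where $\hat\beta=(\beta-1)/\delta$;
- in case III, $\big(-\xi/\delta,\ ((1+\delta^2\bar z^2)\beta-1)/(2\delta^2)\big)$.

As $\delta\to0$ we have $y\to1$, and these charts converge in $C^\infty_{\rm loc}$ to
$$
\text{I: }(z,e),\qquad\text{II: }(e,z),\qquad\text{III: }(z,\ e+Z^2/2). \tag{2.6}
$$

### 2.4. Mixtures

Multiplying all densities and viscosities by one constant, we may assume $\mu_2=\delta^{-3}$. Let $\Sigma$ be the simplex of volume fractions $\theta=(\theta_1,\theta_2,\theta_3)$. The *mixture* $\theta$ is the laminate of the three fluids in direction I. Its density is $\sum\theta_i\rho_i$, and its law is the constant matrix $\operatorname{diag}(a,b)$, where
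$$
\frac1a=\delta\sum\theta_i\frac{\mu_2}{\mu_i},\qquad b=4\delta\sum\theta_i\frac{\mu_i}{\mu_2}.
$$
Laminating mixtures in direction I averages $\theta$.

Any point of $(1,\infty)^2$ lies in the triangle with vertices $(\mu_2/\mu_i,\mu_i/\mu_2)$ once $K$ is large. Hence any finite list of positive diagonal matrices consists of mixtures, provided we first take $\delta$ small and then $K$ large. We identify a mixture with its matrix.

## 3. One material with two laws

### 3.1. The construction

We choose parameters in the following order: $\lambda$ large, $\eta$ small, $\delta$ small, $K$ large. All four are absolute constants. Put
$$
L=\lambda^4,\qquad\bar z=L^{-2},\qquad\kappa=L^{-4},\qquad r=L^{-7}.
$$
In this section $c$, $C$ and $O(\cdot)$ involve only numerical constants, while $C_\lambda$ may depend on $\lambda$ but not on $\eta$ or $\delta$.

There are six *types* of material, indexed by $j\in\mathbb Z/6$. A material of type $j$ is a laminate of materials of type $j+1$.

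| $j$ | mixture $H_j$ | direction | cone $\mathcal K_j$ |
|---|---|---|---|
| 0 | $\mathrm{Id}$ | III | $\mathcal K(\sqrt\eta,\ L)$ |
| 1 | $\mathrm{Id}$ | I | $\mathcal K(L^2,\ \lambda L/4)$ |
| 2 | $\operatorname{diag}(1/\eta,\ 1/\lambda)$ | II | $\mathcal K(\sqrt\eta/L,\ \lambda L/4)$ |
| 3 | $\operatorname{diag}(1,\ 1/2)$ | III | $\mathcal K(\sqrt\eta,\ L)$ |
| 4 | $\mathrm{Id}$ | I | $\mathcal K(L^2,\ \lambda/4)$ |
| 5 | $\operatorname{diag}(1/\eta,\ \lambda^3)$ | II | $\mathcal K(\sqrt\eta/L,\ \lambda/4)$ |

Type 0 is the material that may or may not buckle. Type 3 always kinks, which limits the total strain reaching the next generation. The other types suppress shear and change the rate of compression.

Materials of type $j$ are parametrized by
$$
\mathcal P_j=(\Sigma\times\{0\})\cup(\{H_j\}\times[-2,2]).
$$
We call the last coordinate $\gamma$. Points with $\gamma=0$ are mixtures. The sign of $\gamma$ will select the law, and intermediate values provide Lipschitz transitions. Put $\iota(\theta,\gamma)=(\theta,-|\gamma|)$.

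Let $\Gamma_j^\pm:[0,\infty)\to\mathcal P_{j+1}$ be the piecewise linear path that equals $(H_j,0)$ at $0$, equals $(H_{j+1},0)$ at $1$, and equals $(H_{j+1},\pm2)$ on $[2,\infty)$. A *layer of sign $\pm$ and width $w$ centred at $s_0$* is the profile
$$
s\mapsto\Gamma_j^\pm\big((w/2-|s-s_0|)_+/\eta\big),\qquad s\in\mathbb R/\mathbb Z .
$$

Define $\Phi_j:\mathcal P_j\times\mathbb R/\mathbb Z\to\mathcal P_{j+1}$ as follows. For a mixture $P$, set $\Phi_j(P,s)=P$. For $P=(H_j,\gamma)$, the profile $\Phi_j(P,\cdot)$ is given by these rules.

- For $j=2,4,5$: one layer of sign $\operatorname{sgn}\gamma$ and width $r|\gamma|/2$, centred at $0$.
- For $j=3$: the same, with width $\kappa|\gamma|/2$.
- For $j=1$: two layers, centred at $0$ and $1/2$, with signs $\operatorname{sgn}\gamma$ and $-$. If $|\gamma|\le1$, both have width $r|\gamma|$. If $|\gamma|=1+f$, their widths are $r(1+f/2)$ and $r(1-f/2)$.
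- For $j=0$: the point $(H_1,\gamma')$, where $\gamma'=\gamma$ if $|\gamma|\le1$, and
$$
\gamma'=\operatorname{sgn}\gamma\,\Big(1+\min\big\{1,\ (f\kappa/2-|s|)_+/\eta\big\}\Big)\quad\text{if }|\gamma|=1+f .
$$

The maps $\Phi_j$ are Lipschitz, and
$$
\Phi_j(\iota P,s)=\iota\Phi_j(P,s). \tag{3.1}
$$
Given laws $G_{j+1,P}$, we let $G_{j,P}$ be their laminate in the listed direction, with $\nu$ the distribution of $\Phi_j(P,\cdot)$. We write $G_{j,\gamma}$ when $P=(H_j,\gamma)$.

### 3.2. Invariant classes

Let $\mathcal C_j$ be the class of laws on $\mathcal K_j$ with the following properties. The constants $B_1,B_2$ depend only on $\lambda$ and are fixed in the next proof.

- For $j=0,3$: $|G-H_j|\le\frac1{10}$, and $G$ is $L$-Lipschitz for $d_\eta$.
- For $j=2,5$, with $b=(H_j)_{ee}$: the numbers $\eta G_{zz}$ and $G_{ee}/b$ lie in $[\frac12,2]$, $|G_{ze}|\le1$, the speed is at most $1$, and $G$ is $B_1$-Lipschitz for $d_\eta$.
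- For $j=1,4$: $|G-\mathrm{Id}|\le L^{-5}$, the speed is at most $L^{-5}$, and $G$ is $B_2$-Lipschitz for $d_1$.

**Lemma 3.1.** *Let $(G_{j+1,\gamma})_\gamma$ be a continuous family in $\mathcal C_{j+1}$ with $G_{j+1,0}=H_{j+1}$.*

*(a) Each $G_{j,\gamma}$ is defined on $\mathcal K_j$ and belongs to $\mathcal C_j$.*

*(b) The sub-histories of the components $(H_{j+1},\gamma')$ lie in $\mathcal K_{j+1}$. They lie strictly in it if $\omega$ lies strictly in $\mathcal K_j$.*

*(c) The new family depends continuously on the old one in the uniform norm. For $j\neq0$ it is Lipschitz in $\gamma$, with a constant independent of the old family. For $j=0$ this holds on $|\gamma|\ge1$, while $G_{0,\gamma}=G_{1,\gamma}$ for $|\gamma|\le1$.*

*Proof.* Extend each component law to all histories by McShane's formula, followed by projection onto the convex set of matrices allowed in its class. Then (2.4) is locally uniquely solvable by Picard iteration. The bounds on sub-histories below use only the pointwise conditions on the matrices. They show that the solution exists along all of $\omega$ and does not depend on the extension.

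We compute with the limit charts (2.6) and $y=1$. Every conclusion is obtained with room to spare. The computation uses only bounds on the map $(\omega,G)\mapsto(\xi,\beta,1/m,k,l)$, on its inverse, and on their first derivatives, over a compact set determined by $\lambda$ and $\eta$. The conclusions therefore persist for small $\delta$, uniformly over the classes.

*Types 2 and 5.* Here $m=G_{ee}$, $k=G_{ze}/G_{ee}$ and $l=G_{zz}-mk^2$. The mixture $H_j$ has weight at least $1-r$. Averaging gives
$$
b/m=1+O(rL),\qquad |k|\le r,\qquad \eta l=1+O(r).
$$
For a component in $\mathcal C_{j+1}$ we have $z_P=z$ and $0.4\le m_P\le1.1$. Hence
$$
\tfrac12b\,\dot e\le\dot e_P\le3b\,\dot e . \tag{3.2}
$$
Since $e\le L/(4b)$ on $\mathcal K_j$, we get $e_P\le3L/4$ and $|\dot z_P|\le(2\lambda/L)\sqrt\eta\,\dot e_P$. This proves (b).

These components have speed at most $2L$, so the laminate has speed at most $CrLb(1+b^2)\ll1$. The coefficients in the equation for $e_P$ do not involve $l$, and they are bounded by $C_\lambda$. Estimate (E), with $\Delta=d_\eta(\omega,\tilde\omega)$, gives a Lipschitz constant $C_\lambda$ for $d_\eta$. We take $B_1$ larger than this constant.

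*Types 1 and 4.* Here $m=G_{zz}$, $k=G_{ze}/G_{zz}$, $l=G_{ee}-mk^2$ and $e_P=e$. The mixture $\mathrm{Id}$ has weight at least $1-2r$. All components have $1/m_P\le1$, $|k_P|\le2\eta$ and $l_P\le2L$. So $|G-\mathrm{Id}|\le CrL$, and the speed is at most $Cr$.

For a component in $\mathcal C_{j+1}$ we have $1/m_P\le2\eta$, so
$$
|\dot z_P|\le C\eta L^2\dot e . \tag{3.3}
$$
This proves (b). For these components apply (E) to $x_P=z_P/\eta$. Its equation has coefficients bounded by $C_\lambda$, and $d_\eta(\omega_P,\tilde\omega_P)\le\sup(|e-\tilde e|+|x_P-\tilde x_P|)$. We obtain a Lipschitz constant $C_\lambda$ for $d_1$, and we take $B_2$ larger.

*Types 0 and 3.* Parametrize so that $\dot\beta=1$. Then $\dot e=1+O(\sqrt\eta)$. For each component, omitting the index $P$,
$$
m=G_{zz}-2ZG_{ze}+Z^2G_{ee},\qquad mk=G_{ze}-ZG_{ee},\qquad l=\det G/m,
$$
$$
m\dot Z=\sigma+ZG_{ee}-G_{ze},\qquad m\dot e=G_{zz}-ZG_{ze}-Z\sigma . \tag{3.4}
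$$
Thus $m_P$ is comparable to $1+Z_P^2$. The triple $(1/m_P,k_P,l_P)$ and its derivatives in $(Z_P,G_P)$ are bounded by $C$.

One component, the *host*, has weight at least $1-\kappa$. We mark it by $\circ$. As long as $|Z_\circ|\le1$ we have $|\sigma|\le C$, and hence
$$
|\dot\omega_P|\le C,\qquad |Z_P|\le CL \tag{3.5}
$$
for all components. By (2.5), $\dot Z_\circ=O(\kappa)$ and $Z_\circ=\bar z(1+O(1/L))$. So these bounds hold throughout. The host's equation in (3.4) gives
$$
\sigma=-\bar z\,\big((H_j)_{ee}+O(1/L)\big).
$$

For a component in $\mathcal C_{j+1}$, (3.4) now yields
$$
\dot e_P=\frac{1+O(1/L)}{1+Z_P^2},\qquad|\dot z_P|\le CL\,\dot e_P,\qquad e_P\le2L . \tag{3.6}
$$
This proves (b) for $j=0$. For $j=3$ we have $\sigma=-\bar z(\frac12+O(1/L))$, so $m_P\dot Z_P\ge Z_P/3$ whenever $Z_P\ge\bar z$. Hence $Z_P$ increases and $\dot e_P\le4\dot Z_P/Z_P$. Therefore $e_P\le4\log(CL/\bar z)<\lambda/8$, which proves (b).

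Averaging gives $|G-H_j|\le C\kappa L$ and speed at most $C$. By (E), $G$ is $C_\lambda$-Lipschitz for $d_1$. Two histories in $\mathcal K_j$ are graphs $z=\zeta(e)$ and $z=\tilde\zeta(e)$. On their common interval $|\zeta-\tilde\zeta|\le\sqrt\eta\,d_\eta$, and their final values of $e$ differ by at most $d_\eta$. Consequently
$$
|G[\omega]-G[\tilde\omega]|\le(C+C_\lambda\sqrt\eta)\,d_\eta\le\tfrac12L\,d_\eta .
$$

*Part (c).* The distribution of a layer is Lipschitz in its width for the total variation norm. The same holds for the profile of type 0 as a function of $f$. So (c) follows from (E). ∎

### 3.3. Buckling reproduces itself

Call a family of type 0 *bistable* if the traces $g^\pm$ of $G_{0,\pm2}$ satisfy
$$
|g^--1|\le\frac\kappa4\ \text{ and }\ |g^+-1|\le2\kappa\ \text{ on }[0,L],\qquad g^+\le1-\frac\kappa2\ \text{ on }[\lambda,L]. \tag{3.7}
$$
Let $\mathcal T$ be the map that takes a family of type 0 through the laminations $j=5,4,\dots,0$.

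**Lemma 3.2.** *The map $\mathcal T$ takes bistable families in $\mathcal C_0$ to bistable families. Moreover, in the new laminate $G_{0,2}$, for every history in $\mathcal K_0$, the component $\gamma'=2$ has $|z_P|\ge1$ whenever $e\ge\lambda$.*

*Proof.* For $\gamma\in[-2,-1]$, the two layers of type 1 both have sign $-$, and their total width is $2r$. So the distribution of the profile does not depend on $\gamma$. The new $G_{0,-2}$ is therefore a laminate of identical laws and equals $G_{1,-1}$. This gives the condition on $g^-$.

For the other assertions it suffices to prove them, with room to spare, in the limit $\eta\to0$, where $\delta$ is as small as we wish in terms of $\eta$. Indeed, all traces are equi-Lipschitz, so a sequence of counterexamples has a subsequence along which they converge. The transition zones of the profiles have measure $O(\eta)$ and disappear in the limit.

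*Step 1: the limit equations.* Write $g_j^\pm$ for the limiting trace of $G_{j,\pm2}$, and write $g_6^\pm=g^\pm$ for the input. For $j=2,5$, (2.4) gives
$$
\frac1{g_j^\pm(e)}=\frac{1-r}b+\frac r{g_{j+1}^\pm(E^\pm(e))},\qquad (E^\pm)'=\frac{g_j^\pm}{g_{j+1}^\pm(E^\pm)},\qquad E^\pm(0)=0. \tag{3.8}
$$

For $j=1,4$, the sub-histories are within $C_\lambda\sqrt\eta$ of a straight segment in the distance $d_\eta$, by (3.3). Hence, on all histories of the cone,
$$
\begin{aligned}
G_{4,\pm2}&\to\operatorname{diag}\big(\tfrac1{1-r},\ g_4^\pm(e)\big),& g_4^\pm&=1-r+rg_5^\pm,\\
G_{1,1}&\to\operatorname{diag}\big(\tfrac1{1-2r},\ g_{1,1}(e)\big),& g_{1,1}&=1-2r+rg_2^++rg_2^-,\\
G_{1,2}&\to\operatorname{diag}\big(\tfrac1{1-2r},\ g_{1,2}(e)\big),& g_{1,2}&=g_{1,1}+\tfrac r2(g_2^+-g_2^-).
\end{aligned}
$$

For $j=0,3$, the history becomes $(0,t)$ and two components remain: the host $\circ$ of weight $1-\kappa$, and a band $\bullet$ of weight $\kappa$. If their laws are $\operatorname{diag}(a_i,g_i(e))$, $i\in\{\circ,\bullet\}$, then
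$$
\dot Z_i=\frac{\sigma+g_i(e_i)Z_i}{a_i+g_i(e_i)Z_i^2},\qquad e_i=t+\frac{\bar z^2-Z_i^2}2,\qquad(1-\kappa)Z_\circ+\kappa Z_\bullet=\bar z, \tag{3.9}
$$
with $Z_i(0)=\bar z$. By (2.5), the trace of the laminate is the weighted mean of $a_i\dot Z_i^2+g_i\dot e_i^2$.

We now follow the difference between the two signs outwards. Put
$$
\epsilon_1=\kappa r^2\lambda^6,\qquad\epsilon_2=\kappa\epsilon_1,\qquad\epsilon_3=r^2\lambda^{-2}\epsilon_2=L^{-35}.
$$

*Step 2: types 5 and 4.* We have $E^\pm(e)\ge\lambda^3e/2$. The derivative of $g\mapsto((1-r)/b+r/g)^{-1}$ is $rb^2(1+O(1/L))$ when $|g-1|\le2\kappa$. So (3.7) gives, for all arguments $e$ and $\tilde e$,
$$
|g_4^+(e)-g_4^-(\tilde e)|\le4\epsilon_1,\qquad g_4^+(e)-g_4^-(\tilde e)\le-\epsilon_1/5\quad\text{if }e\ge2\lambda^{-2}. \tag{3.10}
$$

*Step 3: type 3.* Put $\psi^\pm(t)=g_4^\pm(e_\bullet^\pm(t))$. Eliminating $\sigma$ and $Z_\circ$ from (3.9) expresses $\dot Z_\bullet$ as a function of $(Z_\bullet,\psi)$. Its first derivatives are bounded by $C$ on the range (3.5). Gronwall's lemma gives
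$$
|Z_\bullet^+-Z_\bullet^-|\le C\epsilon_1(\exp(Ct)-1).
$$

The trace is a function $\Psi(Z_\bullet,\psi)$. By the minimizing property after (2.5), we may differentiate it with the velocities $\dot Z_i$ held fixed. This gives $\partial_\psi\Psi=\kappa\dot e_\bullet^2$ and $|\partial_Z\Psi|\le C\kappa$. For $t\le c$, $Z_\bullet$ is small and $\dot e_\bullet\ge\frac12$. Using (3.10) and decreasing $c$, we obtain
$$
|g_3^+-g_3^-|(t)\le C\epsilon_2\exp(Ct),\qquad(g_3^+-g_3^-)(t)\le-c\epsilon_2\quad\text{for }4\lambda^{-2}\le t\le c. \tag{3.11}
$$

*Step 4: types 2 and 1.* Now (3.8) reads $E'=((1-r)\lambda g_3(E)+r)^{-1}$, which lies in $[1/\lambda,3/\lambda]$. The functions $g_3^\pm$ are $C$-Lipschitz, by the speed bound in Lemma 3.1. So (3.11) and Gronwall's lemma give
$$
|E^+-E^-|(e)\le C\epsilon_2\,\frac e\lambda\exp(Ce/\lambda).
$$
The derivative of $g_2$ with respect to $g_3$ in (3.8) is comparable to $r\lambda^{-2}$. Decreasing $c$ again, we find
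$$
|g_{1,2}-g_{1,1}|(e)\le C\epsilon_3\exp(Ce/\lambda),\qquad(g_{1,2}-g_{1,1})(e)\le-c\epsilon_3\quad\text{for }\frac4\lambda\le e\le c\lambda. \tag{3.12}
$$

*Step 5: type 0.* In (3.9) we now have $a_\circ=a_\bullet=a$, $g_\circ=g_{1,1}$ and $g_\bullet=g_{1,2}$. Let $D=Z_\bullet-Z_\circ$ and $V(Z,g)=(\sigma+gZ)/(a+gZ^2)$. Then $\dot D=A(t)D+\phi(t)$, where
$$
\phi=V(Z_\circ,g_\bullet(e_\circ))-V(Z_\circ,g_\circ(e_\circ)),
$$
and $A(t)$ is the mean, over $Z$ between $Z_\circ$ and $Z_\bullet$, of
$$
\frac d{dZ}V\Big(Z,\ g_\bullet\big(t+\tfrac12(\bar z^2-Z^2)\big)\Big)=\frac{1-Z^2}{(1+Z^2)^2}+O(1/L).
$$
So $\frac12\le A\le2$ as long as $|Z_\bullet|\le\frac14$.

Since $\partial_gV=Z(a-\sigma Z)/(a+gZ^2)^2$, we have
$$
\phi=\bar z\,(1+O(1/L))\,(g_{1,2}-g_{1,1})(e_\circ),\qquad \dot e_\circ=1+O(\bar z\kappa).
$$
Suppose $t\ge1$ and $|Z_\bullet|\le\frac14$ on $[0,t]$. Then (3.12) gives
$$
\int_0^t\exp\Big(-\!\int_0^sA\Big)\phi(s)\,ds\le\bar z\epsilon_3\Big(-c+\frac C\lambda+C\exp(-c\lambda)\Big)\le-\frac c2\,\bar z\epsilon_3 .
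$$
Thus $|D(t)|\ge cL^{-37}\exp(t/2)$, and $|Z_\bullet|$ reaches $\frac14$ by time $C\log L$. From then on, $|Z_\bullet|$ increases at rate at least $|Z_\bullet|/(2+2Z_\bullet^2)$. Hence $|Z_\bullet|\ge2$ for $t\ge\lambda$.

The host dissipates $1+O(\kappa/L)$. By (3.9), the band dissipates
$$
\frac{ag_\bullet+\sigma^2}{a+g_\bullet Z_\bullet^2}=\frac1{1+Z_\bullet^2}+O(1/L).
$$
So the new trace is
$$
1-\kappa\,\frac{Z_\bullet^2}{1+Z_\bullet^2}+O(\kappa/L).
$$
This satisfies (3.7) with room to spare. ∎

**Proposition 3.3.** *For $P\in\mathcal P_j$ there are laws $G_{j,P}$, jointly Lipschitz in $P$ and the history, and densities $\varrho_j(P)\in[\min\rho_i,\max\rho_i]$, continuous in $P$, with these properties.*

*(a) For mixtures they are those of Section 2.4. Also $G_{j,\gamma}\in\mathcal C_j$, and the family of type 0 is bistable.*

*(b) $G_{j,P}$ is the laminate of the laws $G_{j+1,\Phi_j(P,s)}$, and $\varrho_j(P)=\int\varrho_{j+1}(\Phi_j(P,s))\,ds$.*

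*(c) The materials $P$ and $\iota P$ have the same density, and their laws agree on the trivial history.*

*Proof.* Let $\mathcal X$ be the set of continuous bistable families in $\mathcal C_0$ such that $G_{0,0}=\mathrm{Id}$ and $G_{0,\gamma}$ agrees with $G_{0,-\gamma}$ on the trivial history. This set is closed and convex in the uniform norm. It contains the family $\operatorname{diag}(1,\ 1-\frac12\kappa\gamma_+\min\{1,e\})$.

By Lemmas 3.1 and 3.2 and by (3.1), $\mathcal T$ maps $\mathcal X$ continuously into itself. Its image is equi-Lipschitz on the compact set $[-2,2]\times\mathcal K_0$. Schauder's theorem gives a fixed point, and the intermediate laminates give the other types.

Six steps of the recursion for the densities form a contraction on continuous even functions of $\gamma$ with the prescribed value at $0$, because the layers have total width less than $\frac12$. Its fixed point gives the densities. ∎

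We extend each family $G_{j,P}$ to all histories, keeping it jointly Lipschitz and with values in one compact convex set of positive definite matrices. The *proper domain* of $P$ is $\mathcal K_j$ if $\gamma\ne0$, and the set of all histories if $\gamma=0$. The identities in (b) are used only on proper domains.

## 4. Replacing a laminate by thin layers

From now on, constants may depend on the parameters of Section 3 and on the three fluids.

### 4.1. Media and their solutions

A *medium of type $j$* is a Lipschitz map $P:\mathbb T^2\to\mathcal P_j$. The particle with label $\alpha$ has density $\rho=\varrho_j(P(\alpha))$ and law $G_{j,P(\alpha)}$. The *active set* is the closure of $\{\gamma\ne0\}$. The Lagrangian equations are
$$
\rho v_t=\operatorname{div}S,\qquad S=\mathbb A\nabla v-q\operatorname{cof}F,\qquad\operatorname{cof}F:\nabla v=0,\qquad\int q=0, \tag{4.1}
$$
where $X=\alpha+\int_0^tv$, $F=\nabla X$, and $\mathbb A$ is given by (2.2).

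A solution on $[0,T]$ is *regular* if $\nabla v$ and $q$ are continuous and $v_t\in L^\infty_tL^4$. Then $\det F=1$ and $X(t)$ is a bi-Lipschitz homeomorphism. In Eulerian variables the viscous stress is $\mathbb C\,Du$. By (2.1), $\mathbb C$ is symmetric and elliptic on trace-free symmetric matrices, with bounds common to all media.

We need two facts about the stationary system
$$
-\operatorname{div}(\mathbb CD^0u)+\nabla q=\operatorname{div}f,\qquad\operatorname{div}u=g,\qquad\int q=0,
$$
where $D^0u$ is the trace-free part of $Du$.

**(M)** There is $p\in(2,4)$, depending only on the ellipticity bounds, such that every $H^1$ solution satisfies $\|\nabla u\|_p+\|q\|_p\le C(\|f\|_p+\|g\|_p)$.

This is Meyers' argument [19]. Reduce to $g=0$. The orthogonal projection $\Pi_0$ onto $\{Du:\operatorname{div}u=0\}$ is bounded on every $L^p$, $1<p<\infty$, and has norm $1$ on $L^2$. By interpolation, $\Pi_0(1-c\,\mathbb C)$ is a contraction on $L^p$ for a suitable $c>0$ and $p$ near $2$.

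**(S)** If $\mathbb C$ and $f$ are Hölder continuous and $g=0$, then $\nabla u$ and $q$ are Hölder continuous.

This is the Schauder theory for Stokes-type systems [11]. It applies because $|D^0u|^2=\frac12|\nabla u|^2-\det\nabla u$ and the determinant is a null Lagrangian.

**Prepared data.** Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$. For a small $\varepsilon_0>0$ put
$$
\bar u_0=\varepsilon_0(-\sin x_1\cos x_2,\ \cos x_1\sin x_2),\qquad f_*=-(2\mu_2/\rho_2)\,\bar u_0 .
$$
The *prepared datum* of a medium is the mean-zero, divergence-free solution $u_0$ of
$$
\operatorname{div}(\mathbb A(0)\nabla u_0)-\nabla q_0=\rho w_0,\qquad w_0=f_*+\mathbb Q(u_0\cdot\nabla u_0)+c_0, \tag{4.2}
$$
where the constant vector $c_0$ is fixed by $\int\rho w_0=0$.

By (M) and the bound $\|u\cdot\nabla u\|_p\le C\|u\|^2_{W^{1,p}}$, the contraction principle gives a unique solution in a closed ball $\|u_0\|_{W^{1,p}}\le C\varepsilon_0$. Here $\varepsilon_0$ and $C$ are independent of the medium. The definition ensures the compatibility condition $\operatorname{div}w_0=-\operatorname{cof}\nabla u_0:\nabla u_0$.

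A solution is *admissible* if it is regular, starts from the prepared datum, and its histories lie strictly in $\mathcal K_j$ on the active set.

### 4.2. The linear problem

Let $V(t)=\{\varphi\in H^1:\operatorname{cof}F(t):\nabla\varphi=0\}$ and $a_t(v,\varphi)=\int\mathbb A(t)\nabla v:\nabla\varphi$. Let $V$ and $H$ be the spaces of divergence-free fields in $H^1$ and $L^2$.

**Lemma 4.1.** *Let $X(t)$, $0\le t\le T$, be given bi-Lipschitz homeomorphisms with $X(0)=\mathrm{id}$, and let $F=\nabla X$. Let $\mathbb A$ be a given symmetric tensor. Assume*

- *$|F|,|F^{-1}|,|F_t|,|\mathbb A|,|\mathbb A_t|,\rho,1/\rho\le M$, and $F_{tt}\in L^2_tL^2$;*
- *$a_t(\varphi,\varphi)\ge\|\nabla\varphi\|_2^2/M$ on $V(t)$;*
- *$u_0\in V$ and $w_0$ have $H^1$ norms at most $M$, the first equation of (4.2) holds, and $\operatorname{div}w_0=-\operatorname{cof}F_t(0):\nabla u_0$.*

*Then the linear system (4.1) has a unique solution with $v(0)=u_0$, and*
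$$
\|v(t)\|_{H^1}^2+\|v_t(t)\|_2^2+\int_0^t\|\nabla v_t\|_2^2\le C(M,T)+\frac12\int_0^t\|F_{tt}\|_2^2, \tag{4.3}
$$
$$
\|v_t\|_{L^\infty_tL^4}+\|(\nabla v,q)\|_{C^{1/9}_tL^2}\le C\big(M,T,\|F_{tt}\|_{L^2_tL^2}\big). \tag{4.4}
$$

*Proof.* Uniqueness follows by testing with $v$. Relabelling the particles by their positions at a time $t_0$ preserves the form of the system and gives $F(t_0)=\mathrm{Id}$.

*Step 1: existence and (4.3).* After this relabelling, work on an interval starting at $t_0$ whose length depends only on $M$. By the Piola identity,
$$
\mathbb Q\big((\operatorname{adj}F-\mathrm{Id})v\big)=\nabla\Delta^{-1}\big((\operatorname{cof}F-\mathrm{Id}):\nabla v\big).
$$
This operator has small norm on $L^{4/3}$, $L^2$, $L^4$ and $H^1$. Hence
$$
U(t)=\big(1+\mathbb Q(\operatorname{adj}F-\mathrm{Id})\big)^{-1}
$$
is an isomorphism of each of these spaces, and it maps $V$ onto $V(t)$. Since $\operatorname{adj}F$ is linear in $F$, the derivative $U'$ is bounded on these spaces, and $\|U''\|_{L^4\to L^{4/3}}\le C(1+\|F_{tt}\|_2)$.

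Use the Galerkin method with $v=U\phi$, where $\phi$ lies in a finite-dimensional subspace of $V$ containing $v(t_0)$. The equations are $(\rho v_t,U\psi)+a_t(v,U\psi)=0$ for $\psi$ in that subspace. Put $\varphi=U\phi'=v_t-U'\phi$.

Testing with $\psi=\phi'$ bounds $v$ in $L^\infty_tH^1$ and $\varphi$ in $L^2_tL^2$. Next differentiate the equations in time and take $\psi=\phi'$. Using $v_{tt}=\varphi_t+U''\phi+U'\phi'$, we get
$$
\frac12\frac d{dt}\|\sqrt\rho\,\varphi\|_2^2+a_t(\varphi,\varphi)\le C\|\varphi\|_{H^1}+C\|\varphi\|_2^2+C(1+\|F_{tt}\|_2)\|\varphi\|_4 .
$$
The equation at time $t_0$ bounds $\|\varphi(t_0)\|_2$ by $C(1+\|v_t(t_0)\|_2)$, with $w_0$ in place of $v_t(0)$ at the first step.

Since $\|\varphi\|_4\le\epsilon\|\nabla\varphi\|_2+C_\epsilon\|\varphi\|_2$ for every $\epsilon>0$, we obtain (4.3) on the interval with an arbitrarily small coefficient of $\int\|F_{tt}\|_2^2$. We pass to the Galerkin limit and repeat on finitely many intervals.

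The pressure is recovered from the equation and is bounded in $L^\infty_tL^2$. The equation and the differentiated constraint determine $v_t(t)$ from $v(t)$. So $v_t$ is weakly continuous, the equation holds at every time, and $v_t(0)=w_0$.

*Step 2: proof of (4.4).* Fix $t$ and relabel so that $F(t)=\mathrm{Id}$. For $s\le t$ write $v=\phi+R$, where
$$
R=\mathbb Qv=-\mathbb Q\big((\operatorname{adj}F-\mathrm{Id})v\big).
$$
We have $F_t\in C^{1/2}_tL^2\cap L^\infty\subset C^{1/3}_tL^3$ and $v\in L^\infty_tL^6$. Therefore
$$
\|R(s)\|_{H^1}\le C(t-s),\qquad\|R'(t)\|_{H^1}\le C,\qquad\|R'(s)-R'(t)\|_2\le C(t-s)^{1/3}.
$$

Give $H$ the inner product $(\rho\,\cdot,\cdot)$, and let $A\ge0$ be the self-adjoint operator of the form $a_t$. Then $\phi'+A\phi=f$, where
$$
\langle f(s),\psi\rangle=-(\rho R',\psi)-a_t(R,\psi)+(a_t-a_s)(v,\psi)+\int q\,(\operatorname{cof}F-\mathrm{Id}):\nabla\psi .
$$
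So $f(s)-f(t)$ is the sum of a term of size $C(t-s)^{1/3}$ in $H$ and a term of size $C(t-s)$ in $V'$. Duhamel's formula gives
$$
\phi'(t)=\exp(-tA)\big(\phi'(0)+f(t)-f(0)\big)-\int_0^tA\exp(-(t-s)A)\big(f(s)-f(t)\big)\,ds .
$$

We estimate this in $[H,V]_{1/2}=H\cap H^{1/2}$. The first term is bounded, because $\phi'(0)=(1-\mathbb Q)w_0\in V$. The integrand is bounded by
$$
C(t-s)^{-5/4+1/3}+C(t-s)^{-7/4+1},
$$
which is integrable. Hence $v_t$ is bounded in $H^{1/2}\subset L^4$. This bound is preserved by bi-Lipschitz relabelling.

The equation also gives $\|\phi'(s)-\phi'(t)\|_{V'}\le C(t-s)^{1/3}$. Interpolating with the $H^{1/2}$ bound yields $v_t\in C^{1/9}_tL^2$. Finally $\nabla v\in C^{1/2}_tL^2$ by (4.3), and the equation gives $q\in C_t^{1/9}L^2$. ∎

**Lemma 4.2.** *Two regular solutions for the same medium with the same initial velocity coincide.*

*Proof.* Suppose $v$ and $\tilde v$ agree up to time $t_0$. Relabel at $t_0$ and let $U$ be as above. Put $\Lambda(t)=\int_{t_0}^t\|\nabla(v-\tilde v)\|_2$. Because the law is Lipschitz, $\|F-\tilde F\|_2+\|\mathbb A-\tilde{\mathbb A}\|_2\le C\Lambda$.

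Let $R=U\mathbb Q(\operatorname{adj}(\tilde F-F)\tilde v)$. Then $\varphi=v-\tilde v-R$ lies in $V(t)$, and
$$
\|R\|_{H^1}\le C\Lambda,\qquad\|R_t\|_{4/3}+\Lambda'\le C(\Lambda+\|\nabla\varphi\|_2).
$$
Testing the difference of the equations with $\varphi$ gives
$$
\frac d{dt}\|\sqrt\rho\,\varphi\|_2^2+c\|\nabla\varphi\|_2^2\le C\Lambda\|\nabla\varphi\|_2+C(\Lambda+\|\nabla\varphi\|_2)\|\varphi\|_4 .
$$
Gronwall's lemma for $\|\sqrt\rho\,\varphi\|_2^2+\Lambda^2$ shows that the solutions agree beyond $t_0$. ∎

### 4.3. Homogenization in the uniform norm

A *splitting* of a medium $P$ consists of a direction $\tau$, a probability measure $\nu$ on $\mathbb R/\mathbb Z$, and a Lipschitz map $P':\mathbb T^2\times\mathbb R/\mathbb Z\to\mathcal P_{j'}$. We require that:

- $P'$ is independent of $s$ for $\alpha$ outside the unit disc;
- the law of $P(\alpha)$ is, on its proper domain, the laminate of the laws of $P'(\alpha,s)$;
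- the density of $P(\alpha)$ is the $\nu$-mean of the densities of $P'(\alpha,s)$.

Let $s_h:\mathbb R\to\mathbb R/\mathbb Z$ be Lipschitz maps such that $\phi(s_h)\rightharpoonup\int\phi\,d\nu$ as $h\to0$, for every continuous $\phi$. Define media
$$
P_h(\alpha)=P'\big(\alpha,\ s_h(\alpha\cdot\mathbf n)\big).
$$

The quantities that do not oscillate across the layers are
$$
W=(\partial_\tau v,\ S\mathbf n).
$$
Together with the law of a particle, they determine its motion and stress, as follows. First, $W$ determines $Y=\tau+\int_0^t\partial_\tau v$, and hence $\beta$. Since $\partial F/\partial\xi=Y\otimes\mathbf n$, the traction is $\sigma=S\mathbf n\cdot Y$. Then $\xi$ solves $\dot\xi=\sigma/m-k\dot\beta$, and $F$ is given by (2.3). Finally, $q$ is found from $S\mathbf n\cdot Y^\perp$, because $(\operatorname{cof}F)\mathbf n=Y^\perp$.

Every law is uniformly equivalent to the Newtonian form $\beta^2d\xi^2+d\beta^2/\beta^2$. So $1/m$ and $k$ are bounded while $\beta$ and $1/\beta$ are bounded. The equation for $\xi$ is therefore globally solvable. By Gronwall's lemma, $(\dot F,q,S)$ depends continuously on $W$ and on the material, in the uniform norm.

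We denote by $F^s,q^s,S^s$ the result of this reconstruction for the material $P'(\alpha,s)$.

**Proposition 4.3.** *Let $P$ have an admissible solution $v$ on $[0,T]$, and let $P'$ be a splitting. Let $F^s$ be reconstructed from the field $W$ of this solution. Assume that the history of $F^s(\cdot,\alpha)$ lies strictly in $\mathcal K_{j'}$ for all $(\alpha,s)$ in the closure of the set where $P'$ has $\gamma\neq0$.*

*Then for small $h$ the medium $P_h$ has an admissible solution $v_h$ on the same interval $[0,T]$. Uniformly on $[0,T]\times\mathbb T^2$,*
$$
v_h\to v,\qquad\nabla v_h-\dot F^{s}\big|_{s=s_h(\alpha\cdot\mathbf n)}\to0 . \tag{4.5}
$$

*Proof.* *Step 1: averaging.* Let $F^s,S^s,q^s$ be reconstructed from any continuous $W$, and let $F,S,q$ be their $\nu$-means. Then $F$ has the form (2.3) with $\xi=\int\xi^s\,d\nu$, and the functions $\xi^s$ solve (2.4).

Consider a variation $(Y',\xi')$ in (2.3). It gives tangent vectors $B^s$ to $SL_2$ at $F^s$, whose mean $B$ is the corresponding tangent vector at $F$. Neither $B^s\tau$ nor $S^s\mathbf n$ depends on $s$. Hence
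$$
S:B=\int S^s:B^s\,d\nu=\int\big(\sigma(\xi'+k_s\beta')+l_s\dot\beta\beta'\big)d\nu=\sigma(\xi'+k\beta')+l\dot\beta\beta' .
$$
In the same way, $S:F=\int S^s:F^s\,d\nu=-2q$. Therefore $S=\mathbb A\dot F-q\operatorname{cof}F$ with the law of $P(\alpha)$, as long as the history of $F$ stays in the proper domain.

*Step 2: the initial data.* The coefficients of $P_h$ are Lipschitz in the direction $\tau$, uniformly in $h$. Applying (M) to difference quotients of (4.2) bounds $\partial_\tau\nabla u_{0,h}$ and $\partial_\tau q_{0,h}$ in $L^p$.

At every time we have the identities
$$
\partial_{\mathbf n}\partial_\tau v=\partial_\tau\partial_{\mathbf n}v,\qquad\partial_{\mathbf n}(S\mathbf n)=\rho v_t-\partial_\tau(S\tau). \tag{4.6}
$$
At $t=0$, with $v_t=w_0$, they bound $W_h(0)$ in $W^{1,p}$, and hence in a Hölder space. So $\nabla u_{0,h}$ and $q_{0,h}$ are uniformly bounded, and $w_{0,h}$ is bounded in $H^1$.

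By Step 1, every limit point of $u_{0,h}$ solves (4.2) for $P$, and it lies in the same small ball. Thus $W_h(0)\to W(0)$ uniformly.

*Step 3: solutions up to a stopping time.* Let
$$
M=1+\max_{t,\alpha,s}\big(|\dot F^s|+|q^s|\big)
$$
for the given solution. Fix a small $h$, so that $|\nabla u_{0,h}|+|q_{0,h}|<M$.

Introduce a delay $\varsigma>0$. Put $X=\alpha+\int_0^tv((t'-\varsigma)_+)\,dt'$, compute $F$ and $\mathbb A$ from $X$, and solve (4.1). On each successive interval of length $\varsigma$ this is a linear problem. We continue until time $T$, or until $\max(|\nabla v|+|q|)$ reaches $M$.

Up to that time, $\partial_t\det F=O(M^2\varsigma)$. So $F$ and $F^{-1}$ are bounded, and $X(t)$ remains bi-Lipschitz by continuity in time. Korn's inequality gives the coercivity of $a_t$. The bound on $\mathbb A_t$ follows from the Lipschitz property of the laws. Hence Lemma 4.1 applies.

Since $\int_0^t\|F_{tt}\|_2^2\le\int_0^t\|\nabla v_t\|_2^2$, the last term of (4.3) is absorbed. So (4.4) holds uniformly in $h$ and $\varsigma$.

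Inductively, $F$ and $\mathbb A$ are bounded in $W^{1,p}$ on each step. By (S), $\nabla v$ and $q$ are then bounded. Take difference quotients of (4.1) in a direction $\mathbf d$, treat $\rho v_t\in L^p$ as a force, and apply (M) after changing variables by $X(t)$. This shows that $(\nabla v,q)\in W^{1,p}$, and up to the stopping time
$$
\|\partial_{\mathbf d}\nabla v\|_p+\|\partial_{\mathbf d}q\|_p\le C\big(1+\|\partial_{\mathbf d}\mathbb A\|_p+\|\partial_{\mathbf d}F\|_p\big).
$$
Moreover, pointwise,
$$
|\partial_{\mathbf d}\mathbb A|+|\partial_{\mathbf d}F|\le C\|\partial_{\mathbf d}P_h\|_\infty+C\int_0^t|\partial_{\mathbf d}F_t| .
$$
Gronwall's lemma gives
$$
\|\partial_{\mathbf d}\nabla v\|_{L^\infty_tL^p}+\|\partial_{\mathbf d}q\|_{L^\infty_tL^p}\le C\big(1+\|\partial_{\mathbf d}P_h\|_\infty\big), \tag{4.7}
$$
with $C$ independent of $h$ and $\varsigma$.

For fixed $h$, the bounds (4.4) and (4.7) make $(\nabla v,q)$ equicontinuous in $(t,\alpha)$. Letting $\varsigma\to0$, we obtain a regular solution $v_h$ on an interval $[0,T_h]$, and it satisfies the same bounds. Either $T_h=T$, or $\max(|\nabla v_h|+|q_h|)=M$ at time $T_h$.

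*Step 4: the limit $h\to0$.* For $\mathbf d=\tau$, the bound (4.7) is uniform in $h$. By (4.6) and (4.4), $W_h$ is bounded in $L^\infty_tW^{1,p}\cap C_t^{1/9}L^2$, and is therefore equicontinuous. Extend $W_h$ and $v_h$ as constants in time after $T_h$. Along a subsequence, $T_h\to T_*$, and $W_h\to W_*$ and $v_h\to v_*$ uniformly.

By continuity of the reconstruction, $(\nabla v_h,q_h,S_h)$ differs by $o(1)$, uniformly, from the fields reconstructed from $W_*$ and evaluated at $s=s_h(\alpha\cdot\mathbf n)$. The weak limits are therefore the $\nu$-means of the reconstructed fields. Also $\rho_h\rightharpoonup\rho$, so $\rho\,\partial_tv_*=\operatorname{div}S_*$. By Step 1, $v_*$ is a regular solution for $P$ as long as its histories stay in the proper domains.

By Step 2, $v_*(0)=v(0)$. Suppose $v_*=v$ up to some time before $T_*$. The histories of $v$ lie strictly in the cone on the compact active set, so those of $v_*$ remain in the cone a little longer. Lemma 4.2 then extends the equality. Thus $v_*=v$ and $W_*=W$ on $[0,T_*]$.

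It follows that $\max(|\nabla v_h|+|q_h|)\le M-1+o(1)$, so $T_h=T$ for small $h$. This proves (4.5). Admissibility follows from (4.5) and the strictness assumption. ∎

## 5. Proof of the theorem

Take $\varepsilon<1$, and take $\varepsilon_0$ so small that all prepared data have $W^{1,p}$ norm at most $\varepsilon$. We construct media $P_N^+$ and $P_N^-=\iota P_N^+$, each with an admissible solution on one fixed interval $[0,T]$.

By Proposition 3.3(c), **the two media have the same density $\rho_{0,N}$ and the same prepared datum $u_{0,N}$.** We write $X_N^\pm$ for the flows, $u_N^\pm$ for the Eulerian velocities, and $\mathcal A_N$ for the common active set.

### 5.1. The first medium

Start with the pure fluid 2. Its prepared datum is $\bar u_0$, and its solution is the Taylor–Green vortex $\exp(-2\mu_2t/\rho_2)\,\bar u_0$. At $(t,\alpha)=(0,0)$ this solution has $\dot z=0$ and $\dot e>0$.

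Let $\Gamma:[0,1]\to\mathcal P_1$ be a Lipschitz path from the pure fluid 2 to $(H_1,2)$. Put
$$
P'(\alpha,s)=\Gamma(\chi(\alpha)\chi_1(s)).
$$
Here $\chi$ and $\chi_1$ are cutoffs equal to $1$ near the origin, $\chi$ is supported in a disc of radius at most $\varepsilon$, and $\chi_1(\frac12)=0$. Take direction I, let $\nu$ be the Dirac mass at $\frac12$, and let $s_h(x)=\min\{|x|/h,\frac12\}$. Then $P'$ and $\iota P'$ are both splittings of the pure fluid.

At $(t,\alpha)=(0,0)$ we have $\sigma=0$. So the components $(H_1,\gamma)$ satisfy $\dot e^s=\dot e>0$ and $|\dot z^s|\le\dot e$ there. Hence Proposition 4.3 applies if $T$ and the support of $\chi$ are small. This fixes $T$ and gives $P_0^\pm$. The medium $P_0^+$ has $\gamma=2$ on some disc $\Omega_0$.

### 5.2. The iteration

From now on $\nu$ is Lebesgue measure and $s_h(x)=x/h$. There are two kinds of step. In each, we split $P_N^+$ by a map $P'$, split $P_N^-$ by $\iota P'$, and use **the same $h$** for both.

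*Descending step.* If $P_N^+$ has type $j$, take $P'=\Phi_j(P_N^+,\cdot)$. By Proposition 3.3(b) and (3.1), both $P'$ and $\iota P'$ are splittings. Lemma 3.1(b) gives the hypothesis of Proposition 4.3. The new media have type $j+1$.

*Separating step.* Outside $\mathcal A_N$ the medium is a mixture $\theta(\alpha)$. Consider the function of $s$ that equals the three vertices of $\Sigma$ on consecutive intervals of lengths $\theta_1(\alpha),\theta_2(\alpha),\theta_3(\alpha)$. Let $\tilde\theta(\alpha,s)$ be its moving average over a short length $w$. Take
$$
P'=(1-\chi)\theta+\chi\tilde\theta,
$$
where $\chi$ is a cutoff supported off $\mathcal A_N$, and leave the medium unchanged elsewhere. This is a splitting in direction I. It does not change the type, or the histories on $\mathcal A_N$, so Proposition 4.3 applies. Where $\chi=1$, $P'$ is a pure fluid except on a set of $s$ of measure at most $3w$.

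We repeat cycles of six descending steps followed by one separating step. In all steps $\mathcal A_{N+1}\subset\mathcal A_N$, and points occupied by a pure fluid are never changed. Let $\mathcal M_N$ be the set where the medium is not a pure fluid.

Let $\Delta_N$ be the smallest of $1$ and the nonzero numbers among
$$
\|u_n^+-u_n^-\|_{L^\infty([0,T/i]\times\mathbb T^2)},\qquad 1\le i\le n\le N .
$$
By (4.5), we can choose $h$ at each step so small that the following hold.

**(i)** The velocities $u_N^\pm$, the flows $X_N^\pm$ and their inverses change by at most $2^{-N-3}\Delta_N$ in the uniform norm.

**(ii)** Outside $\mathcal M_N$, the fields $Du_N^\pm\circ X_N^\pm$ change by at most $2^{-N}$. This is possible because $F^s=F$ there.

**(iii)** There is a disc $\Omega_{N+1}\subset\Omega_N$ on which $P_{N+1}^+$ has $\gamma=2$. On this disc, for both signs, $\dot e$ is at least $0.95$ times its value for the corresponding sub-history, and $z$ is within $\frac18$ of its value for that sub-history.

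We impose one further requirement. For a set $\mathcal B$ of labels, let $J_N(\mathcal B)$ be the sum of $|\mathcal B|$ and the two dissipations $\int_0^T\!\int_{\mathcal B}S_N^\pm:\dot F_N^\pm$.

By (2.5) and (4.5), the dissipation densities converge weakly as $h\to0$. So we can arrange
$$
J_{N+1}(\mathcal A_{N+1})\le J_N(\mathcal A_N)+2^{-N}.
$$
When a medium of type 3 is split, the new active set lies in layers of volume fraction $\kappa$. By (3.5), these layers carry at most a fraction $C\kappa<\frac12$ of the dissipation, with $C$ a numerical constant. At these steps we can therefore replace $J_N(\mathcal A_N)$ on the right by $\frac12J_N(\mathcal A_N)$. Hence $J_N(\mathcal A_N)\to0$.

In a separating step, take $\chi=1$ on a large enough compact set, then $w$ small, then $h$ small. This gives $J_{N+1}(\mathcal M_{N+1})\le J_N(\mathcal A_N)+2^{-N}$. Thus:

**(iv)** $J_N(\mathcal M_N)\to0$ along the ends of the cycles.

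### 5.3. The limits are solutions

Let $N\to\infty$ along the ends of the cycles. By (iv), almost every label is eventually occupied by a pure fluid. So $\rho_{0,N}\to\rho_0$ almost everywhere, where $\rho_0$ takes values in $\{\rho_1,\rho_2,\rho_3\}$ and equals $\rho_2$ outside the initial disc.

By (i), $u_N^\pm\to u^\pm$ uniformly, and the flows converge uniformly, together with their inverses, to area-preserving homeomorphisms $X^\pm(t)$. The two limits have the same initial velocity $u_0$, and $\|u_0\|_{W^{1,p}}\le\varepsilon$. The Eulerian densities converge in $C_tL^1$ to $\rho^\pm=\rho_0\circ(X^\pm)^{-1}$.

Each approximate solution satisfies the weak form of (1.1), and the energy equality, with $\mathbb C_NDu_N$ in place of $2\mu(\rho)Du$. The tensors $\mathbb C_N$ are uniformly bounded and elliptic, and they equal the Newtonian viscosity tensor outside $X_N(\mathcal M_N)$. Hence $u_N^\pm$ is bounded in $L^2_tH^1$, and $\mathbb C_N\to2\mu(\rho^\pm)$ in measure.

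By (ii), the fields $Du_N^\pm\circ X_N^\pm$ converge almost everywhere. Their limits are in $L^2$ by Fatou's lemma. Outside $\mathcal M_N$, each field is within $2^{1-N}$ of its limit. On $\mathcal M_N$, its $L^2_tL^2$ norm tends to zero by (iv). So the convergence is strong in $L^2_tL^2$, and therefore $Du_N^\pm\to Du^\pm$ strongly.

We can now pass to the limit in the weak formulation and in the energy equality. This proves assertions 1 and 2. Lions' existence theorem, applied at time $T$, continues both solutions for all later times.

### 5.4. The two solutions differ

Follow the solution with sign $-$ on the discs $\Omega_N$, from one medium of type 0 to the medium of type 0 a full cycle later. The descending steps act on $e$ as follows.

- Types 0, 1 and 4 leave $e$ unchanged. For type 0 this holds because all components have the same law.
- Type 2 multiplies $e$ by at least $1/(2\lambda)$, by (3.2).
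- Type 3 replaces $e$ by at least $c\min\{e,1\}$, with $c$ a numerical constant, by (3.5) and (3.6).
- Type 5 multiplies $e$ by at least $\lambda^3/2$, by (3.2).

Taking (iii) into account, one cycle replaces $e$ by at least $2\min\{e,\lambda\}$.

Fix $i\ge1$ and put $t_*=T/i$. Since $\dot e$ has a positive lower bound on the first active set, there is a stage $N\ge i$, just before a descending step of type 0, at which $e^-(t_*,\alpha)\ge\lambda$ on $\Omega_N$.

Suppose that $u_N^+=u_N^-$ on $[0,t_*]$. Then the two solutions have the same histories up to time $t_*$. Consider the next stage on $\Omega_{N+1}$. By Lemma 3.2 and (iii),
$$
|z^+(t_*)|\ge\tfrac78 .
$$
For the sign $-$, the sub-history equals the history, so
$$
|z^-(t_*)|\le L\sqrt\eta+\tfrac18<\tfrac12 .
$$
The two flows at stage $N+1$ therefore differ on $[0,t_*]$, and so do their Lipschitz velocity fields.

In either case, $u_n^+\not\equiv u_n^-$ on $[0,t_*]$ for some $n\ge i$. By (i), all later steps together change this difference by at most half of its size. Hence $u^+\not\equiv u^-$ on $[0,T/i]$. Since $i$ was arbitrary, assertion 3 follows. ∎
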